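\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ae}{\mathrm{ae}}
\newcommand{\dep}{\mathrm{dep}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\clip}{\mathrm{clip}}
\newcommand{\good}{\mathbf{1}_{\mathrm{good}}}
\newcommand{\PM}{\{-1,1\}^N}

\begin{document}

\title{\bf Unique Games, Hypercube Blocks and Lipschitz Extension\\ from Finite Sets beyond $\sqrt{\log n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Ae(n)$ be the least $K$ such that every $1$-Lipschitz map from an $n$-point subset of a metric space into a Banach space has a $K$-Lipschitz extension to the whole metric space. Johnson and Lindenstrauss proved in 1984 that $K=O(\sqrt{\log n})$ suffices when the target is a Hilbert space. It has been open whether the same bound holds for all targets. We show that it does not: for all large $n$,
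\[
\Ae(n)\ \ge\ \frac{(\log n)^{4/7}}{(\log\log n)^4}.
\]
The best previous lower bound was $\Omega(\sqrt{\log n})$, due to Naor and Rabani. The best known upper bound, due to Lee and Naor, remains $O(\log n/\log\log n)$.

Our construction resembles the scheme by which Khot and Vishnoi separated negative type metrics from $\ell_1$. We build a unique game, replace every vertex of its label extended graph by a hypercube, and decode a supposed extension into Fourier coefficients. We then show that the decoded values cannot vary continuously along the edges of the game.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Lipschitz Extension and its Algorithmic Applications}

Suppose that $S$ is a subset of a metric space $X$, that $Z$ is a Banach space, and that $f:S\to Z$ is $1$-Lipschitz. The Lipschitz extension problem asks for a map $F:X\to Z$ that agrees with $f$ on $S$ and has a small Lipschitz constant. The \emph{absolute extendability constant} $\Ae(n)$ is the supremum of the best achievable constant, over all $X$, $Z$ and $f$ with $|S|\le n$.

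Extension from finite sets is closely tied to graph partitioning. The points of $S$ play the role of terminals, and an extension is a fractional way of assigning every other point to them. Lee and Naor \cite{LN} obtained extension theorems from the random partitions used in algorithms for {\sc 0-Extension} \cite{CKR,FHRT}. Makarychev and Makarychev \cite{MM} showed that the optimal qualities of cut and flow vertex sparsifiers are extension constants for particular targets. Both qualities are therefore bounded in terms of $\Ae(n)$.

The study of $\Ae(n)$ began with Johnson and Lindenstrauss \cite{JL}. For Hilbert space targets they proved an upper bound of $O(\sqrt{\log n})$ and a lower bound of $\Omega(\sqrt{\log n/\log\log n})$. Johnson, Lindenstrauss and Schechtman \cite{JLS} then showed that $O(\log n)$ suffices for every target. Each side has since improved by a power of $\log\log n$:
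\begin{equation}\label{eq:known}
\Omega\big(\sqrt{\log n}\big)\ \le\ \Ae(n)\ \le\ O\Big(\frac{\log n}{\log\log n}\Big).
\end{equation}
The lower bound is due to Naor and Rabani \cite{NR}, and the upper bound to Lee and Naor \cite{LN}. To our knowledge, it was not known whether the exponent $1/2$ can be exceeded. In other words, the Hilbert space bound of 1984 might have held for all Banach spaces.

\subsection{Our Contribution}

We answer this question by improving the exponent in the lower bound of \eqref{eq:known}.

\begin{theorem}[The $\sqrt{\log n}$ Bound Fails for General Targets]\label{thm:ae}
For all sufficiently large $n$,
\[
\Ae(n)\ \ge\ \frac{(\log n)^{4/7}}{(\log\log n)^{4}}.
\]
\end{theorem}

A real-valued Lipschitz function always extends with no loss, but the extension does not depend linearly on the function. Linear extension operators are known to be dual to extension into Banach spaces; see \cite{BB}. Our proof works directly with such operators.

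\begin{theorem}[Linear Extension Operators]\label{thm:linear}
For all sufficiently large $n$, there are a metric space $X$ with at most $2n$ points and a subset $S$ with at most $n$ points such that the following holds. Every linear operator that extends real functions from $S$ to $X$ increases the Lipschitz constant of some function by a factor of at least $(\log n)^{4/7}/(\log\log n)^4$.
\end{theorem}

Lee and Naor \cite{LN} also proved that the loss is $O(\log\kappa)$ whenever $S$ has doubling constant $\kappa$. An $n$-point space has $\kappa\le n$, so their bound cannot be improved to $(\log\kappa)^{c}$ for any $c<4/7$.

We do not determine the order of growth of $\Ae(n)$. Its exponent is now known to lie between $4/7$ and $1$, and we have no reason to believe that $4/7$ is the truth.

\subsection{Related Works}

Our construction resembles that of Khot and Vishnoi \cite{KV}. They first built a unique game in which consistent choices exist locally, but every global choice is discontinuous. They then replaced each vertex by a Boolean hypercube, and used Fourier analysis to turn a good cut of the resulting graph into a continuous choice. Our proof has similar steps, with different ingredients. Our game is a random one on a graph of large girth. The labels decide which directions of each hypercube are present. The object that we decode is a linear operator. We use neither their particular game nor the Unique Games Conjecture.

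The closest earlier lower bound is that of Naor and Rabani \cite{NR}. From them and from \cite{JLS} we take the device of lengthening all distances between terminals by an additive constant. From \cite{NR} we also take the use of the dual of a space of Lipschitz functions as the target. Our hypercube blocks form a variant of a lamplighter graph (see \cite{KaV}), in which one lamp can be switched from many places.

For {\sc 0-Extension}, Schwartz and Tur \cite{ST} passed the $\sqrt{\log n}$ barrier with an integrality gap of $\Omega(\log^{2/3}n)$, using a two-level construction with random matchings. See also the recent hardness result of Chen and Zhu \cite{CZ}. These results concern maps into the terminal set itself and do not give lower bounds on $\Ae(n)$. For recent progress on the particular target $\ell_1$, see \cite{OAI}.

\subsection*{Rest of the Introduction}
The next two subsections are informal, and the proofs do not rely on them. The first explains why earlier constructions stop at $\sqrt{\log n}$. The second describes ours.

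\subsection{Difficulty in Passing $\sqrt{\log n}$}

\noindent{\bf One expander is not enough.} Take a constant degree expander on $n$ vertices, and attach a terminal to each vertex by an edge of length $r$. Sending each vertex to its own terminal costs about $r$. Sending all vertices to one point costs about $(\log n)/r$. One of these is always $O(\sqrt{\log n})$.

\medskip\noindent{\bf Averaging defeats random matchings.} One can try to replace the vertices by clouds and to join the clouds by random matchings. No consistent representatives of the clouds exist, which is bad for a map into the terminals. But a map into a Banach space may send each cloud to its average, and matchings preserve averages. The obstruction therefore has to survive averaging, even averaging with signed weights.

\subsection{Overview of Our Lower Bound}

We construct a graph $Y$ with $\log|Y|=O(N\log N)$, and attach a terminal to each vertex by an edge of length $r$. An extension with constant $K$ assigns to each vertex a signed measure on $Y$. The argument has three steps.

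\subsubsection*{The Unique Game}
A label consists of $N$ tokens, each placed on a fixed tree $\Omega$. The leaves at the bottom of $\Omega$ are called \emph{switches}, and the \emph{depth} of a token is its distance to the nearest switch. Along each edge of the game, every token takes an independent random step. We shape $\Omega$ so that, for each $m$ in a polynomial range, about $N/m$ tokens cross depth $m$ in one step. The label extended graph $B$ of the game has girth at least $3N$.

\subsubsection*{The Hypercube Blocks}
Each vertex of $B$ is replaced by a copy of $\PM$. An edge of $B$ has length $1$ and leaves the hypercube point unchanged. Coordinate $j$ can be flipped, by an edge of small length $\ell$, exactly when token $j$ is on a switch.

\subsubsection*{Soundness}
For a vertex $u$ of $B$, a Fourier coefficient $q_j(u)$ records how well the measures attached to the block of $u$ remember coordinate $j$. Because $B$ is locally a tree, the measures cannot usefully move much farther than $K$ from $u$. We prove three statements.
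\begin{enumerate}
\item If token $j$ is on a switch, then coordinate $j$ is forgotten. Otherwise a short edge is stretched by a factor of about $r/\ell$.
\item If token $j$ is very deep, then coordinate $j$ is remembered on average. Forgetting all such coordinates means travelling a distance of about $N$, which stretches the terminal edges by a factor of about $N/r$.
\item There is no depth at which the change from forgetting to remembering can take place. At depth $m\le\sqrt K$, each step requires $N/m$ flips and costs at least $\ell N/\sqrt K$. At greater depths, a walk of length $K$ brings too few of the tokens to a switch.
\end{enumerate}

\subsubsection*{Quantitative Parameters}
Up to logarithms, we need $r/\ell$, $N/r$ and $\ell N/\sqrt K$ all to be at least $K$. Multiplying the three inequalities gives $N^2\ge K^{7/2}$. Accordingly we take $K\approx N^{4/7}$, $r=N^{3/7}$ and $\ell=N^{-1/7}$.

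\subsection{Organization of the Paper}
Section \ref{sec:prelim} reduces Theorems \ref{thm:ae} and \ref{thm:linear} to a statement about smoothing operators and lists the tools we use. Section \ref{sec:ug} constructs the unique game. Section \ref{sec:space} turns it into a metric space, and Section \ref{sec:sound} contains the soundness analysis. The probabilistic estimates for the game are in Appendix \ref{app:good}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Lipschitz Extension and Smoothing Operators}

Let $(Y,d)$ be a finite metric space and let $r>0$. For $f:Y\to\R$, define
\[
\|f\|=\max_{z\ne z'}\frac{|f(z)-f(z')|}{d(z,z')+2r}.
\]
This seminorm is at most the Lipschitz constant of $f$. It is also at most $\|f\|_\infty/r$.

\begin{defn}[Smoothing]\label{def:smooth}
Let $K\ge1$. A \emph{$(K,r)$-smoothing} of $Y$ is a family $\{P_x\}_{x\in Y}$ of linear functionals on $\R^Y$ such that, for all $x,y\in Y$ and all $f$,
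\begin{align}
|P_xf-P_yf|&\le K\,d(x,y)\,\|f\|,\label{eq:S1}\\
|P_xf-f(x)|&\le K\,r\,\|f\|.\label{eq:S2}
\end{align}
\end{defn}

The functionals need not be positive. However, \eqref{eq:S2} implies that
\begin{equation}\label{eq:S3}
|P_xf|\le 2K\|f\|_\infty .
\end{equation}

Let $S=\{\hat y:y\in Y\}$ be a disjoint copy of $Y$. Extend $d$ to a metric on $X=Y\cup S$ by setting $d(y,\hat z)=d(y,z)+r$, and $d(\hat y,\hat z)=d(y,z)+2r$ for $y\ne z$. The following lemma is standard.

\begin{lemma}\label{lem:reduce}
Suppose that $Y$ has no $(K,r)$-smoothing. Then $\Ae(|Y|)\ge K$. Moreover, every linear extension operator from $S$ to $X$ increases some Lipschitz constant by a factor larger than $K$.
\end{lemma}

\begin{proof}
The seminorm $\|f\|$ is exactly the Lipschitz constant of the function $\hat y\mapsto f(y)$ on $S$. Given a linear extension operator of norm at most $K$, let $P_xf$ be the value at $x$ of the extension of this function. This is a $(K,r)$-smoothing, which proves the second claim.

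For the first claim, let $Z$ be the dual of the space $(\R^Y/\text{constants},\|\cdot\|)$, and fix $z_0\in Y$. Define $\iota:S\to Z$ by $\iota(\hat y)(f)=f(y)-f(z_0)$. This map is $1$-Lipschitz. If $F:X\to Z$ were a $K$-Lipschitz extension of $\iota$, then $P_xf=F(x)(f)+f(z_0)$ would be a $(K,r)$-smoothing.
\end{proof}

\subsection{Our Instance}

Throughout, $k$ is a sufficiently large integer, and
\begin{equation}\label{eq:param}
N=k^7,\qquad \lambda=\ln N,\qquad \rho=k^4,\qquad r=k^3,\qquad \ell=1/k,\qquad K=\rho/\lambda^3 .
\end{equation}
Note that $K\ell/r=\lambda^{-3}$ and $Kr=N/\lambda^3$.

\begin{theorem}[Main Theorem]\label{thm:main}
For every sufficiently large $k$, there is a metric space $Y$ with $|Y|\le N^{14N}$ that has no $(K,r)$-smoothing.
\end{theorem}

\paragraph{Proof of Theorems \ref{thm:ae} and \ref{thm:linear}.}
Given $n$, take the largest $k$ with $N^{14N}\le n$. Then $N=\Theta(\log n/\log\log n)$ and $\lambda=\Theta(\log\log n)$. Hence
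\[
K=N^{4/7}\lambda^{-3}=\Omega\big((\log n)^{4/7}(\log\log n)^{-25/7}\big).
\]
Since $25/7<4$, both theorems follow from Theorem \ref{thm:main} and Lemma \ref{lem:reduce}.\qed

\subsection{Tools}

Besides the Chernoff and Hoeffding bounds, we use three classical facts.

\begin{fact}[Erd\H{o}s and Sachs \cite{ES}]\label{fct:girth}
For all integers $\Delta,g\ge3$, there is a $\Delta$-regular graph with girth at least $g$ and at most $4\Delta^g$ vertices.
\end{fact}

\begin{fact}[Carne \cite{Carne}, Varopoulos \cite{Var}]\label{fct:cv}
Let $Q$ be a symmetric stochastic matrix indexed by the vertices of a finite graph. Suppose that $Q(\omega,\omega')=0$ unless $\omega$ and $\omega'$ are equal or adjacent. Then, for every $t\ge1$,
\[
Q^t(\omega,\omega')\le 2\exp\big(-\mathrm{dist}(\omega,\omega')^2/(2t)\big).
\]
\end{fact}

\begin{fact}[McShane \cite{McS}]\label{fct:mcshane}
A Lipschitz function from a subset of a metric space to an interval $[-a,a]$ extends to the whole space with the same Lipschitz constant and with values in $[-a,a]$.
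\end{fact}

\section{The Unique Games Instance}\label{sec:ug}

A unique game consists of a graph, a label set, and a permutation of the labels for each edge. Its \emph{label extended graph} has a vertex for each pair (vertex, label). Over each edge of the game, it contains the perfect matching given by the permutation. We only need geometric properties of this graph.

\subsection{The Tree and its Flow}

Let $m_0=\lceil k^2\lambda\rceil$. Let $I$ be the largest integer with $2^Im_0\le\sqrt N$, and put
\[
M=2^Im_0,\qquad J=I+1 .
\]
For large $k$ we have $\sqrt N/2<M\le\sqrt N$ and $2\le J\le\lambda$.

The tree $\Omega$ is built from the root downwards. Level $I$ is a single path of $M$ edges, called the \emph{trunk}. For $i=I-1,\dots,0$, attach two paths of $2^im_0$ edges to the lower end of each path of level $i+1$. These new paths form level $i$. Each level has $M$ edges, so $|\Omega|=JM+1\le N$.

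The lower ends of the paths of level $0$ are the \emph{switches}. There are $M/m_0$ of them. Let $\dep(\omega)$ be the distance from $\omega$ to the nearest switch. Every vertex on a path of level $i$ has depth at least $(2^i-1)m_0$. The $M$ vertices of the trunk other than its lower end are called \emph{deep}. They have depth at least $M/2$.

We define an antisymmetric flow $\theta$ on $\Omega$, directed downwards. It has value $t$ on the $t$-th edge of the trunk, counted from the root. It has value $2^im_0$ on every edge of level $i<I$. We also set $\theta(\omega,\omega)=0$. For equal or adjacent $\omega,\omega'$,
\begin{equation}\label{eq:flowsize}
|\theta(\omega,\omega')|\le\min\{M,\ \dep(\omega)+m_0\}.
\end{equation}
Summing over the neighbors $\omega'$ of $\omega$ gives the divergence
\begin{equation}\label{eq:div}
\dv\,\theta(\omega)=\sum_{\omega'}\theta(\omega,\omega')=
\begin{cases}
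1&\text{if $\omega$ is deep},\\
-m_0&\text{if $\omega$ is a switch},\\
0&\text{otherwise}.
\end{cases}
\end{equation}

\subsection{The Instance}

The tree $\Omega$ has maximum degree $3$, so we may color its edges properly with colors $1,2,3$. Let $\tau_c$ be the involution of $\Omega$ that exchanges the ends of each edge of color $c$ and fixes all other vertices.

Let $\Delta=N^4$. By Fact \ref{fct:girth}, there is a $\Delta$-regular graph $\Gamma$ with girth at least $3N$ and at most $4N^{12N}$ vertices. This is the graph of our game, and the label set is $\Omega^N$. For each edge $e$ of $\Gamma$ and each $j\in[N]$, choose a color $c(e,j)$. The permutation of $e$ is the involution
\[
\pi_e(\omega_1,\dots,\omega_N)=\big(\tau_{c(e,1)}\omega_1,\dots,\tau_{c(e,N)}\omega_N\big).
\]

Let $B$ be the label extended graph. Its vertices are the pairs $(a,\omega)\in V(\Gamma)\times\Omega^N$. For each edge $e=\{a,b\}$, the vertex $(a,\omega)$ is adjacent to $(b,\pi_e\omega)$. Since $B$ covers $\Gamma$, it is $\Delta$-regular and has girth at least $3N$. We write $d_B$ for its graph distance, which may be infinite.

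For a vertex $u=(a,\omega)$ of $B$, write $u_j=\omega_j$, and let
\[
D(u)=\{j: u_j\text{ is deep}\},\qquad W(u)=\{j:u_j\text{ is a switch}\}.
\]
A walk in $B$ \emph{touches} coordinate $j$ if $j\in W(v)$ for some vertex $v$ of the walk.

\subsection*{Summary of the Unique Games Instance}

The rest of the proof uses only the following properties. Here $v\sim u$ denotes a uniformly random neighbor of $u$.

\begin{theorem}\label{thm:game}
The colors can be chosen so that all but an $N^{-2}$ fraction of the vertices $u$ of $B$ have the following four properties. We call such vertices \emph{good}.
\begin{enumerate}
\item {\bf Population.} We have $N/(2J)\le|D(u)|\le2N/J$ and $m_0|W(u)|\le2N/J$.

\item {\bf Drift.} For every $j\in[N]$,
\[
\Big|\E_{v\sim u}\,\theta(u_j,v_j)-\tfrac13\dv\,\theta(u_j)\Big|\le 1/N.
\]

\item {\bf Cancellation.} For every $s\in\PM$,
\[
\Pr_{v\sim u}\Big[\Big|\sum_j\theta(u_j,v_j)s_j\Big|>N\lambda\Big]\le N^{-2}.
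\]

\item {\bf Few Deep Touches.} Let $T\le N$ and $m$ be positive integers with $m^2\ge16T\lambda$. Every walk of length at most $T$ from $u$ touches at most $40T^2\lambda/m^2$ of the coordinates $j$ with $\dep(u_j)\ge m$.
\end{enumerate}
\end{theorem}

Independent uniform colors work. The proof is in Appendix \ref{app:good}. We fix such colors from now on.

\section{From Unique Games to a Metric Space}\label{sec:space}

\subsection{The Graph}

Let $Y=V(B)\times\PM$. The \emph{block} of a vertex $u$ of $B$ is $\{u\}\times\PM$, and we say that its points \emph{lie over} $u$. There are two kinds of edges.
\begin{itemize}
\item A \emph{game edge}, of length $1$, joins $(u,\zeta)$ to $(v,\zeta)$ whenever $u$ and $v$ are adjacent in $B$.
\item A \emph{cube edge}, of length $\ell$, joins $(u,\zeta)$ to $(u,\zeta')$ whenever $\zeta$ and $\zeta'$ differ in exactly one coordinate $j$, and $j\in W(u)$.
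\end{itemize}
Let $d$ be the minimum of $N^2$ and the shortest path distance. The truncation only serves to keep $d$ finite. We have
\[
|Y|\le4N^{12N}\cdot N^N\cdot2^N\le N^{14N}.
\]
A path in $Y$ projects to a walk in $B$. This walk touches every coordinate in which the two ends of the path differ.

For the rest of the paper, assume for a contradiction that $\{P_x\}$ is a $(K,r)$-smoothing of $Y$. We always write $x=(u,\zeta)$. Expectations over $x$ or $u$ are uniform. A \emph{random game edge} $(x,y)$ is obtained from a uniform $x$ by choosing $v\sim u$ and setting $y=(v,\zeta)$. Since $B$ is regular, $(x,y)$ and $(y,x)$ have the same distribution.

\subsection{Rigidity}

The next lemma is the sense in which a smoothing cannot move far in $B$.

\begin{lemma}[Rigidity]\label{lem:rigid}
For each $x=(u,\zeta)$, let $h_x:Y\to\R$ vanish over $u$ and over all $u'$ with $d_B(u,u')\ge N$. Suppose that $\|h_x\|\le A$ and $\|h_x\|_\infty\le A_\infty$ for all $x$. Then
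\[
|\E_x\,P_xh_x|\le2KA+4KA_\infty/\Delta .
\]
\end{lemma}

\begin{proof}
Consider the vertices $u'$ with $1\le d_B(u,u')<N$. They split into $\Delta$ \emph{branches}, according to the first edge of the shortest path from $u$. By the girth bound, the branches are disjoint and no edge joins two of them. For a game edge $(x,y)$ with $y=(v,\zeta)$, let $h_{xy}$ be obtained from $h_x$ by setting it to zero over the branch that contains $v$.

We claim that $\|h_{xy}\|\le A$. The only pairs $z,z'$ to check are those where $z'$ lies over the erased branch and $z$ lies over another branch. For these, there is a point $w$ with $h_x(w)=0$ and $d(z,w)\le d(z,z')$. Indeed, if $d(z,z')=N^2$, take any $w$ over $u$. Otherwise, take the first point at which a shortest path from $z$ to $z'$ leaves the branch of $z$. That point lies over $u$ or over a vertex at distance $N$ from $u$. In both cases,
\[
|h_{xy}(z)-h_{xy}(z')|=|h_x(z)-h_x(w)|\le A\,(d(z,z')+2r).
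\]

By \eqref{eq:S1}, we get $|P_xh_{xy}-P_yh_{xy}|\le KA$. Average this over a random game edge, and exchange the names of $x$ and $y$ in the second term. This gives
\begin{equation}\label{eq:rigid}
\big|\E_x\,P_x\big(\E_y h_{xy}-\E_yh_{yx}\big)\big|\le KA .
\end{equation}
Each branch is erased with probability $1/\Delta$, so $\E_yh_{xy}=(1-1/\Delta)h_x$.

Now suppose that $h_{yx}$ is nonzero at a point over $u'$. Then there is a non-backtracking path of length at most $N$ from $u$ to $u'$ whose first step is to $v$. Given $u$ and $u'$, the girth bound allows at most one such $v$. Hence $\|\E_yh_{yx}\|_\infty\le A_\infty/\Delta$. By \eqref{eq:S3} and \eqref{eq:rigid},
\[
(1-1/\Delta)\,|\E_xP_xh_x|\le KA+2KA_\infty/\Delta,
\]
and the lemma follows.
\end{proof}

\section{The Soundness Analysis}\label{sec:sound}

\subsection{Decoding a Smoothing}

Define a cutoff function and the coordinate functions on $Y$ by
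\[
\chi_u(u',\zeta')=\max\Big\{0,\ 1-\frac{d_B(u,u')}{\rho}\Big\},\qquad \xi_j(u',\zeta')=\zeta'_j .
\]
Apply the smoothing to $\chi_u\xi_j$ and restrict the result to the block of $u$. We decode by taking the Fourier coefficient of this restriction at the set $\{j\}$:
\[
q_j(u)=\E_{\zeta}\big[\zeta_j\,P_{(u,\zeta)}(\chi_u\xi_j)\big].
\]
For the identity operator $P_xf=f(x)$, every $q_j(u)$ would equal $1$. The following lemmas are the three statements of the overview. We write $\good$ for the indicator that $u$ is good.

\begin{lemma}[Switches are Forgotten]\label{lem:A}
If $j\in W(u)$, then $|q_j(u)|\le\lambda^{-3}$.
\end{lemma}

\begin{lemma}[Deep Coordinates are Remembered]\label{lem:B}
\[
\E_u\Big[\good\sum_{j\in D(u)}q_j(u)\Big]\ge\frac N{3J}.
\]
\end{lemma}

\begin{lemma}[No Transition]\label{lem:C}
\[
\E_u\Big[\good\Big(\sum_{j\in D(u)}q_j(u)-m_0\sum_{j\in W(u)}q_j(u)\Big)\Big]\le\frac{27N}{\lambda^2}.
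\]
\end{lemma}

\paragraph{Proof of Theorem \ref{thm:main}.}
Combine the three lemmas with the bound $m_0|W(u)|\le2N/J$ for good $u$. We obtain
\[
\frac NJ\Big(\frac13-\frac2{\lambda^3}\Big)\le\frac{27N}{\lambda^2}.
\]
Since $J\le\lambda$, this is false for large $k$. So $Y$ has no $(K,r)$-smoothing.\qed

\medskip
It remains to prove the lemmas. The first is immediate.

\begin{proof}[Proof of Lemma \ref{lem:A}]
Let $f=\chi_u\xi_j$. Then $\|f\|\le\|f\|_\infty/r\le1/r$. Pair each $\zeta$ with the string obtained by flipping its $j$-th coordinate. The two corresponding points over $u$ are joined by a cube edge. By \eqref{eq:S1}, we get $|q_j(u)|\le K\ell/(2r)\le\lambda^{-3}$.
\end{proof}

\subsection{The Deep Coordinates}

\begin{proof}[Proof of Lemma \ref{lem:B}]
For $x=(u,\zeta)$ with $u$ good, define
\[
\varphi_x=\frac JN\sum_{j\in D(u)}\zeta_j\,\xi_j .
\]
By the Population property, $\|\varphi_x\|_\infty\le2$ and $\varphi_x(x)\ge1/2$. By the definition of $q_j$, our goal is to prove that
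\[
\E_x[\good\,P_x(\chi_u\varphi_x)]\ge1/3.
\]
We compare $\chi_u\varphi_x$ with a function that varies much more slowly.

\medskip\noindent{\bf The restriction to the block.}
Let $\Lambda=4\lambda^2/N$. We claim that $\varphi_x$ is $\Lambda$-Lipschitz on the block of $u$. Take two points of the block at distance $\delta$. If $\delta\ge N/\lambda^2$, their values differ by at most $4\le\Lambda\delta$.

Otherwise, a shortest path between them projects to a walk from $u$ of length $T\le\delta$. If $T=0$, no coordinate in $D(u)$ is touched. If $T\ge1$, apply Few Deep Touches with $m=M/2$. This is allowed because $m^2\ge N/16\ge16T\lambda$. In either case, the two points differ in at most $640\delta^2\lambda/N$ coordinates of $D(u)$. So their values differ by at most
\[
\frac{2J}N\cdot\frac{640\delta^2\lambda}N\le\frac{1280\,\delta}{N}\le\Lambda\delta ,
\]
where we used $J\le\lambda$ and $\delta<N/\lambda^2$. This proves the claim.

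\medskip\noindent{\bf A slowly varying extension.}
Consider the function that equals $\varphi_x$ over $u$ and equals $0$ over all $u'$ with $d_B(u,u')\ge N$. It is $\Lambda$-Lipschitz on its domain, because $2\le\Lambda N$. By Fact \ref{fct:mcshane}, it extends to a $\Lambda$-Lipschitz function $\psi_x:Y\to[-2,2]$. By \eqref{eq:S2},
\begin{equation}\label{eq:psi}
P_x\psi_x\ \ge\ \varphi_x(x)-Kr\Lambda\ \ge\ \frac12-\frac4\lambda .
\end{equation}

\medskip\noindent{\bf Applying rigidity.}
The function $\chi_u\varphi_x$ changes by at most $2/\rho$ along a game edge. Along a cube edge it changes by at most $2J/N\le2\ell/\rho$. Its oscillation is at most $4$, so the truncation of $d$ is harmless. Hence it is $(2/\rho)$-Lipschitz.

Put $h_x=\chi_u\varphi_x-\psi_x$ if $u$ is good, and $h_x=0$ otherwise. Since $\Lambda\le1/\rho$ and $\rho\le N$, these functions satisfy the hypotheses of Lemma \ref{lem:rigid} with $A=3/\rho$ and $A_\infty=4$. Together with \eqref{eq:psi}, that lemma gives
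\[
\E_x[\good\,P_x(\chi_u\varphi_x)]\ \ge\ (1-N^{-2})\Big(\frac12-\frac4\lambda\Big)-\frac6{\lambda^3}-\frac{16K}\Delta\ \ge\ \frac13 .\qedhere
\]
\end{proof}

\subsection{Ruling Out a Transition}

Let $\clip(t)$ be the point of $[-N\lambda,N\lambda]$ nearest to $t$, and put
\[
\alpha=\frac{\rho}{N\lambda}=\frac1{k^3\lambda}.
\]
For a game edge from $x=(u,\zeta)$ to $y=(v,\zeta)$, define the test function
\[
g_{xy}=\alpha\cdot\clip\Big(\sum_{j=1}^N\theta(u_j,v_j)\,\zeta_j\,\xi_j\Big).
\]
Then $g_{yx}=-g_{xy}$ and $\|g_{xy}\|_\infty\le\rho$.

A cube edge can change $g_{xy}$ by much more than its length. The next lemma shows that, near $u$, the total excess along any short path is absorbed by the additive term $2r$.

\begin{lemma}\label{lem:test}
If $u$ is good, then $\|\chi_ug_{xy}\|\le9$.
\end{lemma}

We first show how this implies Lemma \ref{lem:C}.

\begin{proof}[Proof of Lemma \ref{lem:C}]
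Let $\mathcal E=\E\,P_x(\chi_ug_{xy})$, where $(x,y)$ is a random game edge. We estimate $\mathcal E$ in two ways.

\medskip\noindent{\bf Upper bound.}
Exchanging $x$ and $y$ shows that $\mathcal E=-\E\,P_y(\chi_vg_{xy})$. Hence
\[
2\mathcal E=\E\,(P_x-P_y)(\chi_ug_{xy})+\E\,P_y\big((\chi_u-\chi_v)g_{xy}\big).
\]
If $u$ is good, the first integrand is at most $9K$, by \eqref{eq:S1} and Lemma \ref{lem:test}. If $u$ is not good, it is at most $4K\rho$, by \eqref{eq:S3}. Since $|\chi_u-\chi_v|\le1/\rho$, the second integrand is at most $2K$, again by \eqref{eq:S3}. Therefore
\[
2\mathcal E\le9K+4K\rho N^{-2}+2K\le12K .
\]

\medskip\noindent{\bf Lower bound.}
Let $\bar g_x=\E_y\,g_{xy}$, so that $\mathcal E=\E_xP_x(\chi_u\bar g_x)$. The vertices $u$ that are not good contribute at most $2K\rho N^{-2}\le K$ in absolute value.

Now let $u$ be good, and evaluate $\bar g_x$ at an arbitrary point of $Y$. The sum inside $\clip$ is at most $NM$ in absolute value. By Cancellation, removing $\clip$ changes its average over $v$ by at most $NM\cdot N^{-2}\le1$. By Drift, replacing each $\E_v\theta(u_j,v_j)$ by $\frac13\dv\,\theta(u_j)$ changes it by at most $1$ more. Using \eqref{eq:div}, we get
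\[
\bar g_x=\frac\alpha3\Big(\sum_{j\in D(u)}\zeta_j\xi_j-m_0\sum_{j\in W(u)}\zeta_j\xi_j\Big)+\epsilon_x,
\qquad\|\epsilon_x\|_\infty\le2\alpha\le1 .
\]
By \eqref{eq:S3}, we have $|P_x(\chi_u\epsilon_x)|\le2K$. Averaging over $\zeta$ and $u$ gives
\[
\mathcal E\ \ge\ \frac\alpha3\,\E_u\Big[\good\Big(\sum_{j\in D(u)}q_j(u)-m_0\sum_{j\in W(u)}q_j(u)\Big)\Big]-3K .
\]

\medskip
Since $\mathcal E\le6K$, the expectation on the right is at most $27K/\alpha=27N/\lambda^2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:test}]
Write $g=g_{xy}$ and $f=\chi_ug$. Let $z,z'\in Y$ be at distance $\delta$. If $\delta\ge\rho$, then $|f(z)-f(z')|\le2\rho\le2\delta$. If $\chi_u$ vanishes at both points, there is nothing to prove. So we may assume that $\delta<\rho$ and $\chi_u(z)>0$.

Let $F$ be the set of coordinates in which $z$ and $z'$ differ. Since $|g|\le\rho$, $|\chi_u(z)-\chi_u(z')|\le\delta/\rho$, and $\clip$ is $1$-Lipschitz,
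\begin{equation}\label{eq:split}
|f(z)-f(z')|\le\delta+2\alpha\sum_{j\in F}|\theta(u_j,v_j)| .
\end{equation}
We split $F$ according to $\dep(u_j)$.

\medskip\noindent{\bf Coordinates of depth less than $m_0$.}
A shortest path from $z$ to $z'$ has at least $|F|$ cube edges, so $|F|\le\delta/\ell$. By \eqref{eq:flowsize}, each of these coordinates has $|\theta(u_j,v_j)|\le2m_0$. Since $\alpha m_0\le2\ell$, they contribute at most $8\delta$ to \eqref{eq:split}.

\medskip\noindent{\bf Coordinates of depth at least $m_0$.}
Walk in $B$ from $u$ to the vertex under $z$ along a shortest path. Then follow the projection of a shortest path from $z$ to $z'$. This walk has length at most $T=2\rho$ and touches all of $F$.

Let $m=2^im_0$ with $i\ge0$. Then $m^2\ge\rho\lambda^2\ge16T\lambda$. By Few Deep Touches, at most $160\rho^2\lambda/m^2$ coordinates of $F$ have depth in $[m,2m)$. By \eqref{eq:flowsize}, each of them has $|\theta(u_j,v_j)|\le3m$. So all coordinates of depth at least $m_0$ contribute at most
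\[
2\alpha\sum_{i\ge0}\frac{480\rho^2\lambda}{2^im_0}=\frac{1920\,\alpha\rho^2\lambda}{m_0}\le\frac{1920\,k^3}{\lambda}\le2r .
\]

\medskip
Altogether, $|f(z)-f(z')|\le9\delta+2r$.
\end{proof}

\appendix

\section{Proof of Theorem \ref{thm:game} (Most Vertices are Good)}\label{app:good}

Choose all colors $c(e,j)$ independently and uniformly. Independently of them, choose a uniform vertex $u=(a,\omega)$. We show that $u$ fails to be good with probability at most $N^{-2}$. The theorem then follows by averaging over the colors.

\medskip\noindent{\bf Population.}
The tokens $\omega_j$ are independent and uniform in $\Omega$. Both $|D(u)|$ and $m_0|W(u)|$ have mean $NM/(JM+1)$, which lies in $[0.9N/J,\,N/J]$. The binomial variables $|D(u)|$ and $|W(u)|$ both have mean at least $\sqrt N$. By the Chernoff bound, the property fails with probability $e^{-\Omega(\sqrt N)}$. From now on, fix a vertex $u$ that has this property. Only the colors remain random.

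\medskip\noindent{\bf Drift.}
The $\Delta$ neighbors $v$ of $u$ correspond to the edges $e$ at $a$, with $v_j=\tau_{c(e,j)}u_j$. The variables $\theta(u_j,v_j)$ are therefore independent over all pairs $(v,j)$. Each lies in $[-M,M]$. Since the edge coloring of $\Omega$ is proper, each has mean $\frac13\dv\,\theta(u_j)$. By Hoeffding's inequality, the property fails for a given $j$ with probability at most
\[
2\exp\big(-\Delta/(2M^2N^2)\big)\le2e^{-N/2}.
\]
We take a union bound over the $N$ coordinates.

\medskip\noindent{\bf Cancellation.}
Fix $s$ and one edge at $a$. By \eqref{eq:div}, the mean of $\sum_j\theta(u_j,v_j)s_j$ has absolute value at most
\[
\tfrac13\big(|D(u)|+m_0|W(u)|\big)\le N\le N\lambda/2.
\]
By Hoeffding's inequality, the sum exceeds $N\lambda$ in absolute value with probability at most
\[
p=2\exp\big(-N\lambda^2/(8M^2)\big)\le2e^{-\lambda^2/8}.
\]
These events are independent for different edges. The probability that at least $\Delta N^{-2}=N^2$ of them occur is at most $(eN^2p)^{N^2}\le e^{-N^2}$. We take a union bound over the $2^N$ strings $s$.

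\medskip\noindent{\bf Few Deep Touches.}
Fix $T\le N$ and $m$ with $m^2\ge16T\lambda$. We may assume that $m\le N$, as no vertex of $\Omega$ is deeper than that. A shorter walk can be prolonged, so it suffices to consider walks of length exactly $T$. Each of them is the unique lift from $u$ of one of the $\Delta^T=N^{4T}$ walks of length $T$ from $a$ in $\Gamma$. Fix one such walk in $\Gamma$.

By the girth bound, the edges of this walk form a tree. Traversing an edge and then returning along it restores the label. So the label of the lift over a visited vertex $b$ is determined by the path from $a$ to $b$ in this tree. That path has some number $t\le T$ of distinct edges, and their colors are independent. Along it, each token takes $t$ steps of the Markov chain that applies a uniformly random $\tau_c$. The transition matrix of this chain satisfies the hypotheses of Fact \ref{fct:cv}.

Let $\dep(u_j)\ge m$. Sum over the at most $T$ visited vertices $b\ne a$ and over the at most $N$ switches. The probability that the lifted walk touches $j$ is then at most
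\[
2TN\,e^{-m^2/(2T)}\le N^3e^{-m^2/(2T)}.
\]
These events are independent for different $j$, since they depend on disjoint sets of colors. Let $h=\lceil40T^2\lambda/m^2\rceil$. The probability that at least $h$ of them occur is at most
\[
\big(N^4e^{-m^2/(2T)}\big)^h\le e^{-hm^2/(4T)}\le N^{-10T},
\]
where the first inequality uses $m^2\ge16T\lambda$. If fewer than $h$ occur, then their number is at most $40T^2\lambda/m^2$. A union bound over the walks, over $m$ and over $T$ shows that the property fails with probability at most $N\sum_{T\ge1}N^{-6T}\le2N^{-5}$.

\medskip
For large $k$, the four failure probabilities add up to less than $N^{-2}$.\qed

\end{document}
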